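\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[a4paper,margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\labelenumi{\textup{\alph{enumi})}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eup}{\mathrm{e}}
\newcommand{\iup}{\mathrm{i}}
\newcommand\Ee{\mathds{E}}
\newcommand\Pp{\mathds{P}}
\newcommand\real{{\mathds{R}}}
\newcommand\rn{{\mathds{R}^n}}
\newcommand\I{\mathds{1}}
\newcommand\supp{\operatorname{supp}}
\newcommand\loc{\mathrm{loc}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Pcal}{\mathcal{P}}

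\begin{document}

\title[Entire solutions of Fisher--KPP equations]{\bfseries On the entire solutions of the Fisher--KPP equation for a class of L\'evy generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all entire solutions $0\leq u\leq 1$ of the Fisher--KPP equation $\partial_tu=\Lcal u+f(u)$ in $\rn$, where $\Lcal$ generates a non-degenerate L\'evy process with exponential moments. Apart from $u\equiv 1$, they correspond one-to-one to the finite measures on a compact set which is explicitly given by the characteristic exponent. For the Laplace operator this proves a conjecture of Hamel and Nadirashvili.
\end{abstract}

\maketitle

A solution $0\leq u\leq 1$ of the \textbf{Fisher--KPP equation} $\partial_tu=\Delta u+f(u)$ in $\rn$ is said to be \textbf{entire} if it is defined for all $t\in\real$. Classically, $f$ is a concave $C^2$-function with $f(0)=f(1)=0$ and $r:=f'(0)>0$. The simplest non-constant entire solutions are the \textbf{planar waves}, which exist for every direction and every speed $c\geq c^*:=2\sqrt r$, and the solutions which do not depend on $x$ (formally, $c=\infty$).

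Hamel and Nadirashvili \cite{HN99,HN01} discovered that these solutions can be mixed. In \cite{HN01} they attach an entire solution to each non-zero finite measure on the set of directions and speeds whose part at $c=c^*$ consists of finitely many atoms. They also prove that an entire solution $0<u<1$ belongs to this family if
\begin{gather}\label{e-HN}
    \lim_{t\to-\infty}\ \sup_{|x|\leq c|t|}u(t,x)=0\quad\text{for some } c>c^*,
\end{gather}
and they conjecture that \emph{every entire solution lies in the closure of their family}. Condition \eqref{e-HN} keeps the solution away from the critical speed $c^*$, where the non-linear term cannot be treated as a small perturbation.

We will prove this conjecture by determining all entire solutions, and we will do so for more general, possibly non-local operators. Let $(X_t)_{t\geq0}$ be a \textbf{L\'evy process} in $\rn$ with \textbf{characteristic exponent} $\psi$, so that $\Ee\,\eup^{\iup\xi\cdot X_t}=\eup^{-t\psi(\xi)}$, cf.\ \cite{sato}. We write $\Pcal_tv(x)=\Ee\, v(x+X_t)$ for its semigroup and $\Lcal_\psi$ for its generator, and we consider
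\begin{gather}\label{e-kpp}
    \partial_tu=\Lcal_\psi u+f(u),\qquad 0\leq u\leq 1,
\end{gather}
in the mild sense, see Section~\ref{sec-prep}. The following assumptions hold throughout.
\begin{itemize}
\item[(A1)] $\Ee\,\eup^{\lambda\cdot X_1}<\infty$ for all $\lambda\in\rn$, and the law of $X_1$ is not carried by a half-space.
\item[(A2)] For some $t>0$ the law of $X_t$ is not singular with respect to Lebesgue measure.
\item[(F)] $f$ is Lipschitz continuous on $[0,1]$, $f(0)=f(1)=0$ and $f>0$ on $(0,1)$. For some $r>0$ and $\delta\in(0,1]$ the function $g(u):=ru-f(u)$ is non-decreasing and satisfies $g(u)\leq Cu^{1+\delta}$.
\end{itemize}
This covers the classical equation. It also covers the non-local dispersal operator $u\mapsto J*u-u$ if $J$ is a probability density which has all exponential moments and charges every half-space $\{y\mid e\cdot y>0\}$, $e\neq 0$.

Our starting point is the paper \cite{BS} by Berger and Schilling. They read off the Liouville and strong Liouville properties of $\Lcal_\psi$ from the real and the imaginary zeros of $\psi$: by the theorems of Choquet and Deny \cite{CD,deny}, the real zeros govern the periods of a solution, and the imaginary zeros list the exponentials from which all positive solutions are built. Let us apply this idea in space-time to the linearized equation $\partial_th=\Lcal_\psi h+rh$. The relevant exponentials are
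\begin{gather*}
    e_\lambda(t,x):=\exp\big(\lambda\cdot x+(\Lambda(\lambda)+r)t\big),\qquad \Lambda(\lambda):=-\psi(-\iup\lambda)=\log\Ee\,\eup^{\lambda\cdot X_1},\quad\lambda\in\rn.
\end{gather*}
It turns out that Deny's representation survives in the non-linear equation \eqref{e-kpp}. The exponentials are replaced by planar waves, and the exponents are restricted to the compact set
\begin{gather*}
    K:=\{\lambda\in\rn\mid \lambda\cdot\nabla\Lambda(\lambda)-\Lambda(\lambda)\leq r\}.
\end{gather*}
For the Laplace operator, $K$ is the ball $\{|\lambda|\leq\sqrt r\}$, and its boundary corresponds to the speed $c^*$. We use the topology of $L^1_\loc(\real\times\rn)$ for solutions and the weak topology for measures.

\begin{theorem*}
    There are non-decreasing functions $U_\lambda$, $\lambda\in K$, with $U_\lambda(-\infty)=0$ and $U_\lambda(\infty)=1$, such that the planar waves $w^\lambda:=U_\lambda(\log e_\lambda)$ are entire solutions of \eqref{e-kpp}, depend continuously on $\lambda$, and have the following properties.
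    \begin{enumerate}
    \item Let $\mu$ be a finite measure on $K$. The solution which starts at time $-T$ from
    \begin{gather*}
        \min\Big\{1,\int_K w^\lambda(-T,\cdot)\,\mu(d\lambda)\Big\}
    \end{gather*}
    converges, as $T\to\infty$, to an entire solution $u^\mu\not\equiv1$.
    \item Every entire solution $u\not\equiv 1$ is equal to $u^\mu$ for exactly one finite measure $\mu$ on $K$.
    \item The map $\mu\mapsto u^\mu$ is a homeomorphism, and $u^\mu\to1$ as $\mu(K)\to\infty$. We have $u^\mu\leq u^{\mu'}$ if, and only if, $\mu\leq\mu'$. For $z\in\real\times\rn$ the translate $u^\mu(\cdot+z)$ corresponds to the measure $e_\lambda(z)\,\mu(d\lambda)$.
    \end{enumerate}
\end{theorem*}

The conjecture of Hamel and Nadirashvili is a consequence, see Corollary~\ref{c-HN}. We are not aware of an earlier proof of it, even for $n=1$.

The parametrization by measures on the \emph{open} ball appears in Alwan \emph{et al.}\ \cite{AHLTZ}. For non-local dispersal, Li, Sun and Wang \cite{LSW} construct finite-dimensional families of entire solutions. If $f$ comes from a branching Brownian motion, critical solutions can be obtained from the derivative martingale of Lalley and Sellke \cite{LS} and from its multivariate version \cite{SBM}; a related classification, for the invariant point processes of branching Brownian motion, is due to Chen, Garban and Shekhar \cite{CGS}. We do not use branching processes, but the functional $M_T$ below is a deterministic relative of the derivative martingale. Two further ideas are borrowed. That the non-linearity acts like a Dirichlet condition on a moving boundary goes back to Bramson \cite{bramson} and Hamel \emph{et al.}\ \cite{HNRR}, and the Tauberian treatment of a single wave follows Carr and Chmaj \cite{CC}.

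After some preparations in Section~\ref{sec-prep}, we use L\'evy bridges in Section~\ref{sec-prob} to study the linearized equation with killing outside a set which is almost a space-time cone. In Section~\ref{sec-lin} we identify the positive solutions of this linear problem with the entire solutions of \eqref{e-kpp} which have `finite mass'. This makes the latter a convex cone on which translations act linearly, and in Section~\ref{sec-cd} we find its extreme rays by the argument of Choquet and Deny. Applications are collected in Section~\ref{sec-notes}.

\section{Some preparations}\label{sec-prep}

A \textbf{solution} of \eqref{e-kpp} on a time interval is a measurable function $u$ with values in $[0,1]$ such that for all $s<t$ in this interval
\begin{gather*}
    u(t)=\Pcal_{t-s}u(s)+\int_s^t\Pcal_{t-\sigma}f(u(\sigma))\,d\sigma.
\end{gather*}
Relations between functions of $x$ are meant to hold Lebesgue almost everywhere. By Picard iteration, every initial value $0\leq u(s)\leq1$ gives a unique solution on $[s,\infty)$. With $A_t:=\eup^{rt}\Pcal_t$ the equation is equivalent to
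\begin{gather}\label{e-duh}
    u(t)=A_{t-s}u(s)-\int_s^tA_{t-\sigma}\,g(u(\sigma))\,d\sigma.
\end{gather}
The difference of two solutions $u,\tilde u$ satisfies a linear equation with a bounded potential which, by (F), does not exceed $r$. Using $f,g\geq0$ and the Feynman--Kac formula, we get
\begin{gather}\label{e-comp}
    \Pcal_{t-s}u(s)\leq u(t)\leq A_{t-s}u(s),\qquad (u-\tilde u)^+(t)\leq A_{t-s}(u-\tilde u)^+(s).
\end{gather}
This contains the comparison principle. It also shows that convergence in $L^1_\loc(\rn)$ at one time carries over to all later times. Hence, entire solutions converge in $L^1_\loc(\real\times\rn)$ if, and only if, they converge in $L^1_\loc(\rn)$ for every $t$, and the limit is a solution. Since we look backwards in time, we abbreviate
\begin{gather*}
    u_T:=u(-T,\cdot).
\end{gather*}

By (A2), the law of some $X_t$ dominates a multiple of Lebesgue measure on a ball $B_0$. A change of the unit of time does not affect $K$, so we may assume that $t=1$:
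\begin{gather}\label{e-minor}
    \Pcal_1v(x)\geq A'v(x):=c_0\int_{B_0}v(x+y)\,dy,\qquad v\geq0.
\end{gather}
We write $A:=A_1$ and $A'':=A-A'$; these operators preserve positivity.

By (A1), $\Lambda$ is smooth, has a positive definite Hessian and grows faster than linearly. Therefore, its Legendre transform $I\geq0$ is smooth and convex with compact level sets, $\nabla I=(\nabla\Lambda)^{-1}$, and $I$ vanishes only at $\nabla\Lambda(0)$. The set $K=\nabla I(\{I\leq r\})$ is the closure of $K^\circ:=\nabla I(\{I<r\})$. We define the \textbf{depth} of the point $(-T,x)$ by
\begin{gather}\label{e-depth}
    D_T(x):=T\big(r-I(x/T)\big),\qquad\text{so that}\qquad \sup_{\lambda\in\rn}e_\lambda(-T,x)=\eup^{-D_T(x)}.
\end{gather}
It is a Lipschitz function of $(T,x)$ as long as $x/T$ stays bounded. Let $Z$ be an independent standard normal vector, $Y_T:=Z+X_T$, and let $p_T>0$ be the density of $Y_T$. We set
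\begin{gather*}
    \ell_T:=(\log T)^{5/4},\qquad \Omega_T:=\{D_T\geq-\ell_T\},\qquad \phi_T:=\tfrac1T\,(D_T+2\ell_T)^+,\\
    N_T(v):=\eup^{rT}\,\Ee\, v(Y_T),\qquad M_T(v):=N_T(\phi_Tv).
\end{gather*}
We call $M_T(v)$ the \textbf{mass} of $v$. For $v\geq 0$ we have
\begin{gather}\label{e-NM}
    N_{T-s}(A_sv)=N_T(v),\qquad M_T(v)\leq CN_T(v),\qquad N_T(\I_{\Omega_T}v)\leq \frac{T}{\ell_T}\,M_T(v).
\end{gather}

Constants $c,C>0$ depend only on $\psi$ and $f$, and $C_m$ may also depend on $m$. We write $\epsilon_T$ for any quantity which depends only on $T,\psi,f$ and is $O(T^{-k})$ for all $k$; an example is $T^n\eup^{-c\ell_T}$. The times $S,T$ are at least $S_0$, where $S_0$ is a large integer on which the constants do not depend.

Fix a closed ball $B$ which contains the $1$-neighbourhood of $\nabla I(\{I\leq 2r\})$ and put
\begin{gather*}
    \Phi_T(x):=\int_Be_\lambda(-T,x)\,d\lambda.
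\end{gather*}
Then $A_s\Phi_T=\Phi_{T-s}$, $N_T(\Phi_T)=\int_B\eup^{|\lambda|^2/2}\,d\lambda$, and $\log\Phi_T(x)$ is Lipschitz in $(T,x)$.

\begin{lemma}\label{l-phi}
    We have $cT^{-n/2}\exp\min\{-D_T,rT\}\leq\Phi_T\leq C\eup^{-D_T}$. In particular,
    \begin{gather}\label{e-tail}
        N_T(\I_{\{D_T\leq a\}})\leq CT^{n/2}\eup^{a}\quad\text{for } a\geq -rT,\qquad\text{and}\qquad N_T(\I_{\Omega_T^c})\leq\epsilon_T.
    \end{gather}
\end{lemma}
\begin{proof}
    The upper bound follows from \eqref{e-depth}. Let $y:=x/T$ if $I(x/T)\leq2r$; otherwise, let $y$ be the point between $\nabla\Lambda(0)$ and $x/T$ where $I(y)=2r$. For $\lambda:=\nabla I(y)$ convexity gives $\lambda\cdot(x-Ty)\geq0$, so $\log e_\lambda(-T,x)\geq T(I(y)-r)=\min\{-D_T(x),rT\}$. On the half-ball of all $\lambda'$ with $|\lambda'-\lambda|\leq T^{-1/2}$ and $(\lambda'-\lambda)\cdot(x-Ty)\geq0$, Taylor's formula yields $e_{\lambda'}(-T,x)\geq c\,e_\lambda(-T,x)$. This proves the lower bound, and \eqref{e-tail} follows from Markov's inequality.
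\end{proof}

Denote by $\Pp^\lambda$ the Esscher transform, which has the density $\exp(\lambda\cdot Y_T-T\Lambda(\lambda)-\frac12|\lambda|^2)$ up to time $T$. Under $\Pp^\lambda$, $X$ is a L\'evy process with exponent $\psi_\lambda(\xi)=\Lambda(\lambda)-\Lambda(\lambda+\iup\xi)$. The law of $X_1$ still dominates a multiple of Lebesgue measure on $B_0$. Thus, locally uniformly in $\lambda$,
\begin{gather}\label{e-zeros}
    \Re\psi_\lambda(\xi)\geq c\min\{|\xi|^2,1\}.
\end{gather}
This is a quantitative form of the condition on the real zeros in \cite{BS}.

\begin{lemma}\label{l-bridge}
    Let $I(x/T)\leq2r$ and $\lambda:=\nabla I(x/T)$.
    \begin{enumerate}
    \item $cT^{-n/2}\eup^{D_T(x)}\leq\eup^{rT}p_T(x)\leq CT^{-n/2}\eup^{D_T(x)}$.
    \item $\Pp(X_T-X_{T-s}\in\cdot\mid Y_T=x)\leq C\,\Pp^\lambda(X_s\in\cdot)$ for $0\leq s\leq T/2$.
    \item $\Ee(|Z|\mid Y_T=x)\leq C\sqrt{\log T}$.
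    \end{enumerate}
\end{lemma}
\begin{proof}
    Under $\Pp^\lambda$ the density of $Y_T$ is
    \begin{gather*}
        p^\lambda_T(y)=(2\pi)^{-n}\int_\rn\eup^{\iup\xi\cdot(\lambda-y)-|\xi|^2/2-T\psi_\lambda(\xi)}\,d\xi,
    \end{gather*}
    and \eqref{e-zeros} gives $p_T^\lambda\leq CT^{-n/2}$. At the point $x=T\nabla\Lambda(\lambda)$, the substitution $\xi\mapsto\xi/\sqrt T$ and dominated convergence show that $T^{n/2}p^\lambda_T(x)\to\det(2\pi\nabla^2\Lambda(\lambda))^{-1/2}$, uniformly for $\lambda\in B$. Hence, $p^\lambda_T(x)\geq cT^{-n/2}$. Since $p_T(x)=\eup^{-TI(x/T)+|\lambda|^2/2}p_T^\lambda(x)$, we get a).

    Conditional laws given $Y_T=x$ are the same under $\Pp$ and $\Pp^\lambda$. The law in b) is therefore $p^\lambda_{T-s}(x-y)\,\Pp^\lambda(X_s\in dy)/p^\lambda_T(x)$, which proves b). In the same way, for $a\geq|\lambda|$,
    \begin{gather*}
        \Pp(|Z|>a\mid Y_T=x)=\frac{\Ee^\lambda\big[\eup^{-|x-X_T-\lambda|^2/2}\,\I_{\{|x-X_T|>a\}}\big]}{(2\pi)^{n/2}\,p_T^\lambda(x)}\leq CT^{n/2}\eup^{-(a-|\lambda|)^2/2},
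    \end{gather*}
    and c) follows by integration.
\end{proof}

By Lemma~\ref{l-bridge}.a), the weights $\eup^{rT}p_T(x)$ and $\phi_T(x)$ change only by bounded factors if a point $(T,x)$, with $x\in\Omega_T$ and $T$ large, is moved by a bounded amount. Together with Lemma~\ref{l-phi} this shows, for every $v\geq0$ which vanishes outside $\Omega_T$,
\begin{gather}\label{e-Aprime}
    N_{T-1}(A'v)\geq cN_T(v),\qquad M_{T-1}(A'v)\geq cM_T(v),\qquad A'v\leq CT^nN_T(v)\,\Phi_{T-1}.
\end{gather}

\section{A probabilistic estimate}\label{sec-prob}

The next lemma says that the linear evolution almost conserves the mass, and that it leaves little weight near $\{D_T=0\}$.

\begin{lemma}\label{l-step}
    Let $v\geq0$.
    \begin{enumerate}
    \item If $v$ vanishes outside $\Omega_T$ and $0\leq s\leq1$, then $|M_{T-s}(A_sv)-M_T(v)|\leq C\ell_TT^{-2}N_T(v)$.
    \item If $v$ vanishes outside $\Omega_{2T}$, then $N_T\big(\I_{\{|D_T|\leq T^{1/4}\}}A_Tv\big)\leq CT^{3/4}M_{2T}(v)$.
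    \end{enumerate}
\end{lemma}
\begin{proof}
    a) By the Markov property, $M_{T-s}(A_sv)=N_T(bv)$ with $b(x):=\Ee(\phi_{T-s}(Y_{T-s})\mid Y_T=x)$. We have to show that $|b-\phi_T|\leq C\ell_TT^{-2}$ on $\Omega_T$. Condition on $Y_T=x\in\Omega_T$, and put $\lambda:=\nabla I(x/T)$, $W:=X_T-X_{T-s}$ and
    \begin{gather*}
        V:=\frac{Y_{T-s}}{T-s}-\frac xT=\frac{sx/T-W}{T-s}.
    \end{gather*}
    As the increments of $X$ are exchangeable, $\Ee(W\mid Z,X_T)=sX_T/T$. By Lemma~\ref{l-bridge}.c),
    \begin{gather*}
        |\Ee(V\mid Y_T=x)|=\frac{s\,|\Ee(Z\mid Y_T=x)|}{T(T-s)}\leq C\ell_TT^{-2}.
    \end{gather*}
    Lemma~\ref{l-bridge}.b) gives $\Ee(\eup^{|W|}\mid Y_T=x)\leq C$, and so $\Ee(|V|^2\mid Y_T=x)\leq CT^{-2}$. If $|W|\leq c\ell_T$ with a small $c$, then $D_{T-s}(Y_{T-s})\geq-2\ell_{T-s}$, and Taylor's formula yields
    \begin{gather*}
        \phi_{T-s}(Y_{T-s})=\phi_T(x)-\lambda\cdot V+O\big(|V|^2+\ell_TT^{-2}\big).
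    \end{gather*}
    The event $\{|W|>c\ell_T\}$ contributes at most $\epsilon_T$ to the conditional expectation of each of these terms. This proves a).

    b) In view of \eqref{e-NM} it is enough to show that $\Pp(|D_T(Y_T)|\leq T^{1/4}\mid Y_{2T}=x)\leq CT^{-1/4}$ for $x\in\Omega_{2T}$. Put $y:=x/(2T)$, $\lambda:=\nabla I(y)$ and $W:=X_T-Ty$; note that $W$ is centred under $\Pp^\lambda$. By Lemma~\ref{l-bridge}.b), our probability is at most $C\,\Pp^\lambda(|D_T(Ty-W)|\leq T^{1/4})$. Chebyshev's inequality gives $\Pp^\lambda(|W|>T^{5/8})\leq CT^{-1/4}$, and for $|W|\leq T^{5/8}$ we have
    \begin{gather*}
        D_T(Ty-W)=T(r-I(y))+\lambda\cdot W+O(T^{1/4}).
    \end{gather*}
    If $I(y)\leq r/2$, this is larger than $T^{1/4}$. Otherwise $|\lambda|\geq c$, and $\lambda\cdot W$ has to lie in a fixed interval of length $CT^{1/4}$. By the Berry--Esseen theorem, this has probability at most $CT^{-1/4}$.
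\end{proof}

Combining Lemma~\ref{l-step}.a) with \eqref{e-NM} and \eqref{e-tail}, we get for all bounded $v\geq0$
\begin{gather}\label{e-frac}
    M_{T-s}(A_sv)\leq CM_T(v)+\epsilon_T\|v\|_\infty,\qquad 0\leq s\leq1.
\end{gather}
From now on $S,S',T$ and the index $\sigma$ are integers, unless we say otherwise. The \textbf{killed evolution} is defined by
\begin{gather*}
    G_{T,T}v:=\I_{\Omega_T}v,\qquad G_{S,T}v:=\I_{\Omega_S}A\,G_{S+1,T}v,\quad S<T.
\end{gather*}

\begin{lemma}\label{l-G}
    Let $v\geq0$ with $M_T(v)<\infty$, and write $M_\sigma:=M_\sigma(G_{\sigma,T}v)$, $N_\sigma:=N_\sigma(G_{\sigma,T}v)$.
    \begin{enumerate}
    \item $|M_{S'}-M_S|\leq C\ell_{S'}N_{S'}/S'$ if $S'/3\leq S\leq S'\leq T$.
    \item $M_S\leq CM_T(v)$ if $S\leq T$.
    \item $N_S\leq CS^{3/4}M_T(v)$ and $|M_{S'}-M_S|\leq CS^{-1/5}M_T(v)$ if $S\leq S'\leq T/2$.
    \end{enumerate}
\end{lemma}
\begin{proof}
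    The sequence $N_\sigma$ is non-decreasing. In the step from $\sigma$ to $\sigma-1$ the amount $N_\sigma-N_{\sigma-1}$ is killed, and this happens on a set where $\phi_{\sigma-1}\leq C\ell_\sigma/\sigma$. By Lemma~\ref{l-step}.a),
    \begin{gather*}
        |M_\sigma-M_{\sigma-1}|\leq C\ell_\sigma\sigma^{-2}N_\sigma+C\ell_\sigma\sigma^{-1}(N_\sigma-N_{\sigma-1}).
    \end{gather*}
    Summation gives a). Because of \eqref{e-NM}, this implies b) for $S\geq T/3$.

    Let $M^*:=\max_{S_0\leq\sigma\leq T}M_\sigma<\infty$ and $\sigma\leq T/2$. On $\{D_\sigma>\sigma^{1/4}\}$ we have $\phi_\sigma\geq\sigma^{-3/4}$. On the rest of $\Omega_\sigma$ we use $G_{\sigma,T}v\leq A_\sigma G_{2\sigma,T}v$ and Lemma~\ref{l-step}.b). Thus, $N_\sigma\leq C\sigma^{3/4}M^*$. If we apply a) on dyadic blocks, we obtain $|M_{S'}-M_S|\leq CS^{-1/5}M^*$ for $S\leq S'\leq T/2$. Therefore, $M^*\leq CM_T(v)+CS_0^{-1/5}M^*$. Since $S_0$ is large, b) and c) follow.
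\end{proof}

We take $S_0$ so large that $CS_0^{-1/5}\leq\frac14$ in Lemma~\ref{l-G}.c). The minorization \eqref{e-minor} turns integral bounds into pointwise bounds.

\begin{lemma}\label{l-point}
    Let $m\geq1$ and $T\leq\infty$. Assume that the functions $v_\sigma\geq0$, $S\leq\sigma<T+1$, satisfy $v_{\sigma-1}\leq Av_\sigma$, $N_\sigma(v_\sigma)\leq m\sigma$, and $v_\sigma\leq1$ outside $\Omega_\sigma$. If $T<\infty$, assume also that $v_T\leq mT^{n+1}\Phi_T$. Then $v_S\leq CmS^{n+1}\Phi_S$.
\end{lemma}
\begin{proof}
    By Lemma~\ref{l-phi}, $\I_{\Omega_\sigma^c}\leq\Phi_\sigma$. With \eqref{e-Aprime} we find
    \begin{gather*}
        v_{\sigma-1}\leq A''(\I_{\Omega_\sigma}v_\sigma)+Cm\sigma^{n+1}\Phi_{\sigma-1}.
    \end{gather*}
    Since $A'\Phi_\sigma\geq c\Phi_{\sigma-1}$, and again by \eqref{e-Aprime}, there is some $q<1$ such that $A''\Phi_\sigma\leq q\Phi_{\sigma-1}$ and $N_{\sigma-1}(A''(\I_{\Omega_\sigma}v))\leq qN_\sigma(v)$ for all $v\geq0$. Iterating $k$ times, we get $v_S\leq CmS^{n+1}\Phi_S+\rho_k$, where $0\leq\rho_k\leq(A'')^kv_{S+k}$ and $N_S(\rho_k)\leq q^km(S+k)$. If $T=\infty$, let $k\to\infty$. If $T<\infty$, take $k=T-S$ and note that $\rho_k\leq q^{T-S}mT^{n+1}\Phi_S\leq CmS^{n+1}\Phi_S$.
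\end{proof}

Let $\Hcal$ be the convex cone of all sequences $h=(h_T)_{T\geq S_0}$ such that
\begin{gather*}
    h_T\geq0,\qquad h_S=G_{S,T}h_T\quad(S\leq T),\qquad \sup\nolimits_TM_T(h_T)<\infty.
\end{gather*}
We regard $\Hcal$ as a subset of the Fr\'echet space $\prod_TL^1(\Omega_T)$, and we set $|h|:=M_{S_0}(h_{S_0})$. By Lemma~\ref{l-G}.c), the masses $M_T(h_T)$ converge, and they differ from their limit by at most a quarter of it. Using also Lemma~\ref{l-point} and homogeneity, we see that
\begin{gather}\label{e-hbounds}
    \tfrac12|h|\leq M_T(h_T)\leq2|h|,\qquad N_T(h_T)\leq C|h|T^{3/4},\qquad h_T\leq C|h|T^{n+1}\Phi_T.
\end{gather}

\begin{lemma}\label{l-compact}
    The base $\Hcal_1:=\{h\in\Hcal\mid|h|=1\}$ is compact and convex.
\end{lemma}
\begin{proof}
    Convexity is obvious, and $\Hcal_1$ is closed by \eqref{e-hbounds}. Define $G''_{S,T}$ like $G_{S,T}$, with $A''$ in place of $A$. Then
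    \begin{gather*}
        h_S=\sum_{S<\sigma\leq T}G''_{S,\sigma-1}A'h_\sigma+G''_{S,T}h_T.
    \end{gather*}
    For fixed $\sigma$ the functions $A'h_\sigma$, $h\in\Hcal_1$, are uniformly bounded and uniformly Lipschitz, so each term of the sum stays in a compact subset of $L^1(\Omega_S)$. The remainder is at most $Cq^{T-S}T^{n+1}\Phi_S$, with $q$ from the previous proof, and this tends to $0$ as $T\to\infty$.
\end{proof}

\section{Towards a linear problem}\label{sec-lin}

Bounded functions hardly feel the killing, since they have almost no weight outside $\Omega_T$.

\begin{lemma}\label{l-sub}
    Let $0\leq v_\sigma\leq1$, $S\leq\sigma\leq T$, be such that $R_\sigma:=Av_\sigma-v_{\sigma-1}\geq0$. Then
    \begin{gather}
        \label{e-sub1} M_S(v_S)\leq CM_T(v_T)+\epsilon_S,\\
        \label{e-sub2} N_S(v_S)\leq CS^{3/4}M_T(v_T)+\epsilon_S\quad\text{if } S\leq T/2,\\
        \label{e-sub3} M_S(|v_S-G_{S,T}v_T|)\leq C\sum_{S<\sigma\leq T}M_{\sigma-1}(R_\sigma)+\epsilon_S.
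    \end{gather}
\end{lemma}
\begin{proof}
    Telescoping gives
    \begin{gather*}
        v_S=G_{S,T}v_T-\sum_{S<\sigma\leq T}G_{S,\sigma-1}R_\sigma+\Big[\I_{\Omega_S^c}v_S+\sum_{S<\sigma\leq T}G_{S,\sigma-1}A(\I_{\Omega_\sigma^c}v_\sigma)\Big].
    \end{gather*}
    By \eqref{e-NM}, \eqref{e-tail} and Lemma~\ref{l-G}.b), both $M_S$ and $N_S$ of the square bracket are at most $\epsilon_S$. Now all three estimates follow from Lemma~\ref{l-G}.
\end{proof}

Let $u,\tilde u$ be solutions on $[-T,\infty)$. By \eqref{e-comp}, we may apply \eqref{e-sub2} to $(u-\tilde u)^+$, and $N_s((u_s-\tilde u_s)^+)$ is non-decreasing in the real variable $s\geq0$. This gives the stability estimate
\begin{gather}\label{e-stab}
    N_s\big((u_s-\tilde u_s)^+\big)\leq CS^{3/4}M_T\big((u_T-\tilde u_T)^+\big)+\epsilon_S,\qquad 0\leq s\leq S\leq T/2.
\end{gather}
Letting first $T\to\infty$ and then $S\to\infty$, we obtain for entire solutions
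\begin{gather}\label{e-order}
    \lim_{T\to\infty}M_T\big((u_T-\tilde u_T)^+\big)=0\implies u\leq\tilde u.
\end{gather}

The next lemma shows that the non-linearity destroys only little mass.

\begin{lemma}\label{l-lin}
    Let $m\geq1$, and let $u$ be a solution on $[-T,\infty)$ with $M_T(u_T)\leq m$ and $u_T\leq mT^{n+1}\Phi_T$. Then
    \begin{gather*}
        M_S(|u_S-G_{S,T}u_T|)\leq C_mS^{-1/5}+C\ell_TT^{-1}N_T(u_T),\qquad S\leq T.
    \end{gather*}
\end{lemma}
\begin{proof}
    By \eqref{e-sub1}, \eqref{e-NM} and \eqref{e-tail} we have $N_\sigma(u_\sigma)\leq C_m\sigma$, so Lemma~\ref{l-point} gives $u_\sigma\leq C_m\sigma^{n+1}\Phi_\sigma$ for all $\sigma\leq T$. Let $0\leq s\leq1$ and $R:=A_su_\sigma-u_{\sigma-s}\geq 0$. We insert $g(u)\leq Cu^{1+\delta}$ into \eqref{e-duh}. Since $\log\Phi$ is Lipschitz and $X$ has all exponential moments, we get $R\leq C_m\sigma^{2n+2}\Phi_{\sigma-s}^{1+\delta}$. On $\{D_{\sigma-s}\geq\ell_\sigma\}$ this is at most $C_m\epsilon_\sigma\Phi_{\sigma-s}$, and outside this set $\phi_{\sigma-s}\leq C\ell_\sigma/\sigma$. Hence,
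    \begin{gather}\label{e-abs}
        M_{\sigma-s}(A_su_\sigma-u_{\sigma-s})\leq C_m\epsilon_\sigma+C\ell_\sigma\sigma^{-1}\big(N_\sigma(u_\sigma)-N_{\sigma-s}(u_{\sigma-s})\big).
    \end{gather}
    We use this with $s=1$ in \eqref{e-sub3} and sum over dyadic blocks. By \eqref{e-sub2}, $N_\sigma(u_\sigma)\leq C_m\sigma^{3/4}$ for $\sigma\leq T/2$, so these indices contribute at most $C_mS^{-1/5}$. The remaining ones contribute at most $C_m\epsilon_T+C\ell_TT^{-1}N_T(u_T)$.
\end{proof}

We write $\Ecal$ for the set of entire solutions of \textbf{finite mass}, i.e.\ with $\|u\|:=\sup_{T}M_T(u_T)<\infty$. If $\|u\|\leq m$, then \eqref{e-sub2} and Lemma~\ref{l-point} show that
\begin{gather}\label{e-ubounds}
    N_T(u_T)\leq C_mT^{3/4},\qquad u_T\leq C_mT^{n+1}\Phi_T.
\end{gather}
In particular, the constant $1$ is not in $\Ecal$.

\begin{proposition}\label{p-H}
    The formula $(Hu)_S:=\lim_{T\to\infty}G_{S,T}u_T$ defines a bijection $H:\Ecal\to\Hcal$ such that $|Hu|\leq C\|u\|$, $\|u\|\leq C(1+|Hu|)$ and
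    \begin{gather}\label{e-close}
        M_T(|u_T-(Hu)_T|)\leq C_mT^{-1/5}\quad\text{if }\|u\|\leq m.
    \end{gather}
    Both $H$ and $H^{-1}$ preserve the order and are continuous on bounded sets.
\end{proposition}
\begin{proof}
    Let $\|u\|\leq m$. By \eqref{e-ubounds} and Lemma~\ref{l-lin}, $M_T(|u_T-G_{T,T'}u_{T'}|)\leq C_mT^{-1/5}$ for $T\leq T'$. Applying $G_{S,T}$ and Lemma~\ref{l-G}.b), we see that $(G_{S,T}u_T)_T$ is a Cauchy sequence in $L^1(\Omega_S)$. The limits form an element $Hu\in\Hcal$ which satisfies \eqref{e-close} and $|Hu|\leq C\|u\|$. The bound for $\|u\|$ follows from \eqref{e-sub1}, \eqref{e-close} and \eqref{e-hbounds}. Clearly, $u\leq\tilde u$ implies $Hu\leq H\tilde u$. The converse follows from \eqref{e-close} and \eqref{e-order}; in particular, $H$ is injective.

    Let $h\in\Hcal$, $|h|\leq m$, and let $u^{(T)}$ be the solution which starts at time $-T$ from $\min\{1,h_T\}$. By \eqref{e-hbounds} and Lemma~\ref{l-phi}, $\{h_T>1\}\subset\{D_T\leq\ell_T\}$ for large $T$, and so $M_T((h_T-1)^+)\leq C_m\ell_TT^{-1/4}$. Lemmas~\ref{l-lin} and \ref{l-G}.b) yield
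    \begin{gather*}
        M_S(|u^{(T)}_S-h_S|)\leq C_mS^{-1/5},\qquad S\leq T.
    \end{gather*}
    For large $T,T'\geq S$ and $s\leq S'\leq S/2$ we infer from \eqref{e-stab} that
    \begin{gather*}
        N_s(|u^{(T)}_s-u^{(T')}_s|)\leq C_m(S')^{3/4}S^{-1/5}+\epsilon_{S'}.
    \end{gather*}
    Thus, $u^{(T)}$ converges to an entire solution $u$ with $M_S(|u_S-h_S|)\leq C_mS^{-1/5}$. It follows that $u\in\Ecal$ and, by Lemma~\ref{l-G}.b), that $Hu=h$.

    On a bounded set, $u\mapsto(Hu)_S$ is the uniform limit of the continuous maps $u\mapsto G_{S,T}u_T$. Conversely, if $Hu^k\to Hu$, then $\limsup_kM_T(|u^k_T-u_T|)\leq C_mT^{-1/5}$ by \eqref{e-close}, and \eqref{e-stab} gives $u^k\to u$.
\end{proof}

The cone $\Hcal$ is defined in terms of the sets $\Omega_T$, which are not translation invariant. Nevertheless, translations act linearly on it. For $z=(s,y)\in\real\times\rn$ write $\tau_zu:=u(\cdot+z)$.

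\begin{lemma}\label{l-shift}
    \begin{enumerate}
    \item The set $\Ecal$ is translation invariant, and $\Theta_z:=H\tau_zH^{-1}$ is a jointly continuous action of $\real\times\rn$ on $\Hcal$.
    \item Let $(u^a)$ be a bounded and continuous family in $\Ecal$, indexed by a compact metric space, and let $\pi$ be a finite signed measure such that $\int Hu^a\,\pi(da)=0$. Then $v:=\int u^a\,\pi(da)$ satisfies $M_T(|v_T|)\to0$ as $T\to\infty$ through the real numbers, and $\int\Theta_zHu^a\,\pi(da)=0$ for all $z$.
    \end{enumerate}
    In particular, $\Theta_z$ is additive and positively homogeneous, and it commutes with such integrals.
\end{lemma}
\begin{proof}
    Let $v$ be a bounded function and let $z=(s,y)$ stay in a bounded set. We compare the weights at $(T,x)$ and $(T-s,x+y)$ if $x+y\in\Omega_{T-s}$, and we use \eqref{e-tail} otherwise. This gives for large real $T$
    \begin{gather}\label{e-shift}
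        M_T(|(\tau_zv)_T|)\leq CM_{T-s}(|v_{T-s}|)+C\epsilon_T\|v\|_\infty,
    \end{gather}
    where $C$ now depends on the bound for $z$. By \eqref{e-frac}, $M_T(u_T)\leq C(1+\|u\|)$ for real $T$. Hence, \eqref{e-shift} and \eqref{e-sub1} show that $\|\tau_zu\|\leq C(1+\|u\|)$. Since $(z,u)\mapsto\tau_zu$ is continuous, a) follows from Proposition~\ref{p-H}.

    In the situation of b), \eqref{e-close} shows that $M_T(|v_T|)\to0$ along the integers. For $0\leq s\leq1$,
    \begin{gather*}
        |v_{T-s}|\leq A_s|v_T|+\int\big(A_su^a_T-u^a_{T-s}\big)\,|\pi|(da).
    \end{gather*}
    By \eqref{e-frac}, \eqref{e-abs} and \eqref{e-ubounds}, $M_{T-s}$ of the right-hand side tends to $0$, uniformly in $s$. This proves the first claim. Now \eqref{e-shift} gives $M_T(|(\tau_zv)_T|)\to0$, and the second claim follows if we apply $G_{S,T}$ and let $T\to\infty$.
\end{proof}

It remains to deal with solutions of infinite mass. We will see in the next section that the following lemma leaves only $u\equiv1$.

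\begin{lemma}\label{l-inf}
    If $u$ is an entire solution and $u\notin\Ecal$, then there is some $h\in\Hcal\setminus\{0\}$ such that $u\geq H^{-1}(mh)$ for all $m\geq1$.
\end{lemma}
\begin{proof}
    Put $\ell'_T:=(\log T)^{3/2}$ and $u'_T:=\I_{\{D_T\geq\ell'_T\}}u_T$. We show first that $M_T(u'_T)$ is unbounded. Assume that $M_T(u'_T)\leq m$ for all $T$. The rest of the mass of $u_T$ sits in $\{-2\ell_T\leq D_T\leq\ell'_T\}$, where $\phi_T\leq3\ell'_T/T$. From $u_T\leq A_Tu_{2T}$, Lemma~\ref{l-step}.b) and \eqref{e-tail} we get for large $T$
    \begin{gather*}
        M_T(u_T)\leq m+1+T^{-1/5}M_{2T}(u_{2T})\qquad\text{and}\qquad M_T(u_T)\leq m+CT^{n/2}\eup^{\ell'_T}.
    \end{gather*}
    Iterate the first inequality $k$ times. The remainder is at most $2^{-k(k-1)/10}M_{2^kT}(u_{2^kT})$, and it tends to $0$ because $M_{2^kT}(u_{2^kT})\leq\exp O(k^{3/2})$ by the second inequality. Thus, $M_T(u_T)\leq2(m+1)$ for large $T$, contradicting $u\notin\Ecal$.

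    From now on let $T\to\infty$ along a sequence such that $M_{T+1}(u'_{T+1})\to\infty$. Define $v^{(T)}:=a_TA'u'_{T+1}$, where $a_T$ is determined by $M_T(v^{(T)})=1$. This function vanishes outside $\{D_T\geq\ell'_T/2\}$. Together with \eqref{e-Aprime} this shows that
    \begin{gather*}
        a_T\to0,\qquad N_T(v^{(T)})\leq2T/\ell'_T,\qquad v^{(T)}\leq CT^{n+1}\Phi_T.
    \end{gather*}
    Since $\ell_T/\ell'_T\to0$, Lemma~\ref{l-G}.a) and c) give $M_{S_0}(G_{S_0,T}v^{(T)})\geq\frac12$ for large $T$. By Lemmas~\ref{l-G}.b) and \ref{l-point}, the functions $G_{S,T}v^{(T)}$ have bounded mass and do not exceed $CS^{n+1}\Phi_S$. Along a subsequence they converge for every $S$ in the weak$^*$ topology of $L^\infty(\Omega_S)$, and the limits form an element $h\in\Hcal\setminus\{0\}$.

    Fix $m\geq1$. As soon as $ma_T\leq1$, we have $mv^{(T)}\leq\Pcal_1u_{T+1}\leq u_T$. The solution which starts at time $-T$ from $mv^{(T)}$ stays below $u$, so Lemma~\ref{l-lin} yields
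    \begin{gather*}
        M_S\big((mG_{S,T}v^{(T)}-u_S)^+\big)\leq C_mS^{-1/5}+C_m\ell_T/\ell'_T.
    \end{gather*}
    By weak lower semicontinuity, $M_S((mh_S-u_S)^+)\leq C_mS^{-1/5}$. The claim follows from \eqref{e-close} and \eqref{e-order}.
\end{proof}

\section{A Choquet--Deny argument}\label{sec-cd}

A solution dominates averages of its own translates. For an extreme point this is only possible if the translates are multiples of it.

\begin{lemma}\label{l-cd}
    If $h$ is an extreme point of $\Hcal_1$, then there are $\lambda\in\rn$ and $\kappa\in\real$ such that
    \begin{gather}\label{e-eigen}
        \Theta_zh=\eup^{\lambda\cdot y+\kappa s}\,h\qquad\text{for all } z=(s,y).
    \end{gather}
\end{lemma}
\begin{proof}
    Let $u:=H^{-1}h$. By \eqref{e-minor} and stochastic continuity, the laws of $X_t$ dominate a fixed multiple of Lebesgue measure on a fixed ball for all $t$ in some interval $[1,t_1]$. Because of \eqref{e-comp}, there is a non-empty bounded open set $O\subset\real\times\rn$ with $u\geq c\int_O\tau_zu\,dz$. For every Borel set $O'\subset O$ we conclude that
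    \begin{gather*}
        h':=c\int_{O'}\Theta_zh\,dz\leq h.
    \end{gather*}
    Both $h'$ and $h-h'$ belong to $\Hcal$, so $h'$ is a multiple of $h$. Shrinking $O'$ to a point, we see that $\Theta_zh=\omega(z)h$ for $z\in O$, where $\omega(z):=|\Theta_zh|>0$. Since $\Theta_z$ is positively homogeneous, the points $z$ with this property form a subgroup of $\real\times\rn$. It has interior points, so it is the whole group. Finally, $\omega$ is continuous and multiplicative, and \eqref{e-eigen} follows.
\end{proof}

In order to solve \eqref{e-eigen} we need a version of Ikehara's Tauberian theorem, see \cite[Proposition 2.3]{CC}.

\begin{theorem}[Ikehara--Delange]\label{t-ikehara}
    Let $V:[0,\infty)\to(0,\infty)$ be non-increasing, $\alpha>0$ and $k\in\{1,2\}$. Assume that $F(\zeta):=\int_0^\infty V(s)\eup^{\zeta s}\,ds$ converges for $\Re\zeta<\alpha$, and that $(\alpha-\zeta)^kF(\zeta)$ extends holomorphically to a neighbourhood of the line $\Re\zeta=\alpha$, with a positive value at $\alpha$. Then $V(s)/(s^{k-1}\eup^{-\alpha s})$ has a finite and positive limit as $s\to\infty$.
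\end{theorem}

\begin{lemma}\label{l-waves}
    \begin{enumerate}
    \item If $h\in\Hcal_1$ satisfies \eqref{e-eigen}, then $\lambda\in K$ and $\kappa=\Lambda(\lambda)+r$. Moreover, $H^{-1}h=U(\log e_\lambda)$ for a non-decreasing function $U$ with limits $0$ and $1$.
    \item For every $\lambda\in K$ there is exactly one $h^\lambda\in\Hcal_1$ such that $\Theta_zh^\lambda=e_\lambda(z)h^\lambda$ for all $z$. The map $\lambda\mapsto h^\lambda$ is continuous. If $\lambda\in K^\circ$, then $H^{-1}h^\lambda$ is bounded by a multiple of $e_\lambda$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    a) Let $u:=H^{-1}h$. Since $H^{-1}$ preserves the order, $\tau_zu\geq u$ whenever $\lambda\cdot y+\kappa s\geq0$. The only constant solutions are $0$ and $1$, and $u$ is neither of them. Hence, $(\lambda,\kappa)\neq0$ and $u(t,x)=U(\lambda\cdot x+\kappa t)$ with a non-decreasing $U$. The limits $U(\pm\infty)$ are constant solutions, so they are $0$ and $1$. By \eqref{e-ubounds}, $u_T(x)\leq CT^{n+1}\eup^{-rT}$ for $|x-T\nabla\Lambda(0)|\leq1$. Therefore, $U$ decays exponentially at $-\infty$.

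    Let $0<\Re\zeta<\alpha$, with $\alpha\in(0,\infty]$, be the maximal strip of convergence of $\widehat U(\zeta):=\int_\real U(s)\eup^{-\zeta s}\,ds$. By monotonicity, $U(s)=O(\eup^{\beta s})$ for every $\beta\in(0,\alpha)$. Thus, $\widehat g(\zeta):=\int_\real g(U(s))\eup^{-\zeta s}\,ds$ converges for $0<\Re\zeta<(1+\delta)\alpha$. Put
    \begin{gather*}
        \chi(\zeta):=\Lambda(\zeta\lambda)+r-\zeta\kappa.
    \end{gather*}
    Transforming \eqref{e-duh} gives $\widehat U=\eup^{t\chi}\widehat U-\widehat g\int_0^t\eup^{s\chi}\,ds$ for all $t>0$, that is,
    \begin{gather*}
        \chi(\zeta)\,\widehat U(\zeta)=\widehat g(\zeta),\qquad 0<\Re\zeta<\alpha.
    \end{gather*}
    For real $\zeta$ we have $0<\widehat g\leq r\widehat U$, so $0<\chi\leq r$ on $(0,\alpha)$. Since $|\chi(\zeta)|\to\infty$ as $\zeta\to+\infty$, we see that $\alpha<\infty$; in particular, $U>0$. By Landau's theorem on Laplace transforms of positive functions \cite[Chapter II, \S5]{widder}, $\alpha$ is a singular point of $\widehat U$. Hence, $\chi(\alpha)=0$ and $\chi'(\alpha)\leq0$.

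    If $\lambda=0$, then $\chi$ is affine. If $\lambda\neq0$, then $\chi''(\alpha)>0$, and \eqref{e-zeros} gives $\Re\chi(\alpha+\iup\eta)=-\Re\psi_{\alpha\lambda}(\eta\lambda)<0$ for real $\eta\neq0$. In both cases $\alpha$ is the only zero of $\chi$ on the line $\Re\zeta=\alpha$, and its order $k$ is $1$ or $2$. Theorem~\ref{t-ikehara}, applied to $V(s)=U(-s)$, yields
    \begin{gather}\label{e-asym}
        U(s)\sim a\,|s|^{k-1}\eup^{\alpha s},\quad s\to-\infty,\qquad\text{for some } a>0.
    \end{gather}
    Note that $\alpha$, being the smallest positive zero of $\chi$, and $k$ depend only on $(\lambda,\kappa)$.

    We claim that for every $\tilde u=\widetilde U(\lambda\cdot x+\kappa t)\in\Ecal$ and $b>0$
    \begin{gather}\label{e-ratio}
        \lim_{s\to-\infty}\widetilde U(s)/U(s)=b\implies H\tilde u=b\,h.
    \end{gather}
    Indeed, $\chi(\alpha)=0$ and \eqref{e-depth} give $\alpha(\lambda\cdot x-\kappa T)=\log e_{\alpha\lambda}(-T,x)\leq-D_T(x)$. Thus, $|\tilde u_T-bu_T|\leq o(1)\,u_T$ uniformly on $\{D_T\geq\ell_T\}$. By \eqref{e-ubounds}, the mass of $\tilde u_T+bu_T$ outside this set is $O(\ell_TT^{-1/4})$. So $M_T(|\tilde u_T-bu_T|)\to0$, and \eqref{e-ratio} follows from Lemma~\ref{l-G}.b).

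    For $\tilde u=\tau_zu$, \eqref{e-asym} and \eqref{e-ratio} show that $\Theta_zh=\eup^{\alpha(\lambda\cdot y+\kappa s)}h$. A comparison with \eqref{e-eigen} gives $\alpha=1$. The relations $\chi(1)=0$ and $\chi'(1)\leq0$ mean that $\kappa=\Lambda(\lambda)+r$ and $\lambda\in K$.

    b) Uniqueness follows from \eqref{e-asym} and \eqref{e-ratio}. For the existence, let first $\lambda\in K^\circ$ and $\kappa:=\Lambda(\lambda)+r$; in this paragraph constants may depend on $\lambda$. Since $\chi(1)=0$ and $\chi'(1)<0$, there is some $\beta\in(1,1+\delta]$ with $\chi(\beta)<0$. Observe that $A_se^\beta_\lambda(t-s,\cdot)=\eup^{s\chi(\beta)}e_\lambda^\beta(t,\cdot)$. The solutions which start at time $-T$ from $\min\{1,e_\lambda\}$ stay below $\min\{1,e_\lambda\}$, so they decrease to an entire solution $u\leq e_\lambda$ as $T\to\infty$. As $N_T(e_\lambda(-T,\cdot))$ is constant, $u\in\Ecal$. If we use $(e_\lambda-1)^+\leq e_\lambda^\beta$ and $g(u)\leq Cu^\beta$ in \eqref{e-duh}, we find
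    \begin{gather*}
        0\leq e_\lambda-u\leq Ce_\lambda^\beta.
    \end{gather*}
    In particular, $u\neq0$, and $|\tau_zu-e_\lambda(z)u|$ is bounded by a multiple of $e_\lambda^\beta$. Since $N_T(e^\beta_\lambda(-T,\cdot))=C\eup^{T\chi(\beta)}\to0$, we get $\Theta_zHu=e_\lambda(z)Hu$. We can now take $h^\lambda:=Hu/|Hu|$. This is equal to $\Theta_zHu$ for a suitable $z$, so $H^{-1}h^\lambda=\tau_zu\leq e_\lambda(z)e_\lambda$.

    By Lemmas~\ref{l-compact} and \ref{l-shift}, the set of all $(\lambda,h)\in K\times\Hcal_1$ with $\Theta_zh=e_\lambda(z)h$ for all $z$ is compact. Its projection contains $K^\circ$, hence all of $K$. By uniqueness it is the graph of a map, and a map with compact graph is continuous.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of the main theorem]
    For a finite measure $\mu$ on $K$ we define
    \begin{gather*}
        w^\lambda:=H^{-1}h^\lambda,\qquad h^\mu:=\int_Kh^\lambda\,\mu(d\lambda),\qquad u^\mu:=H^{-1}h^\mu.
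    \end{gather*}
    By Lemma~\ref{l-waves}, $(w^\lambda)$ is a continuous family of planar waves. The elements $h^\mu$ with $\mu(K)=1$ form a compact convex subset of $\Hcal_1$, and by Lemmas~\ref{l-cd} and \ref{l-waves} it contains all extreme points. The Krein--Milman theorem shows that $\mu\mapsto h^\mu$ maps onto $\Hcal$. By Lemma~\ref{l-shift},
    \begin{gather}\label{e-deny}
        \Theta_zh^\mu=\int_Ke_\lambda(z)\,h^\lambda\,\mu(d\lambda),\qquad\text{and so}\qquad|\Theta_zh^\mu|=\int_Ke_\lambda(z)\,\mu(d\lambda).
    \end{gather}
    The first identity is the rule for translates in c). The second shows that $h^\mu$ determines the Laplace transform of $\mu$. Thus, $\mu\mapsto u^\mu$ is a continuous bijection onto $\Ecal$. We have $u^\mu\leq u^{\mu'}$ if, and only if, $h^{\mu'}-h^\mu\in\Hcal$; by the uniqueness of the representation this is equivalent to $\mu\leq\mu'$.

    Let $\mu\neq0$. As $m\to\infty$, the solutions $u^{m\mu}$ increase to an entire solution $u^\infty\neq0$. Since $\lambda\mapsto e_\lambda(z)$ is bounded on $K$, \eqref{e-deny} implies $\tau_zu^\infty\leq u^\infty$ for all $z$. Hence, $u^\infty$ is constant, and so $u^\infty\equiv1$. By Lemma~\ref{l-inf}, every entire solution outside $\Ecal$ is identically $1$. This proves b).

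    Assume that $\mu_k(K)\to\infty$. Passing to a subsequence, we may assume that $\bar\mu_k:=\mu_k/\mu_k(K)$ converges to a probability measure $\mu$. For every $m$ and large $k$ we have $u^{\mu_k}\geq u^{m\bar\mu_k}$, and the right-hand side tends to $u^{m\mu}$. Therefore, $u^{\mu_k}\to1$. So our map extends to a continuous bijection from the one-point compactification of the cone of finite measures onto the set of all entire solutions. Such a map is a homeomorphism, and c) follows.

    For a), put $v:=\int_Kw^\lambda\,\mu(d\lambda)$. By Lemma~\ref{l-shift}.b),
    \begin{gather*}
        M_T\big(|\min\{1,v_T\}-u^\mu_T|\big)\leq M_T(|v_T-u^\mu_T|)\to0
    \end{gather*}
    as $T\to\infty$ through the real numbers. We pass to the integer part of $T$ with \eqref{e-comp} and \eqref{e-frac}, and then we apply \eqref{e-stab}.
\end{proof}

\section{Consequences and complements}\label{sec-notes}

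We begin with the classical equation, where $\Lambda(\lambda)=|\lambda|^2$.

\begin{corollary}[Conjecture of Hamel and Nadirashvili]\label{c-HN}
    Let $f\in C^2[0,1]$ be concave with $f(0)=f(1)=0$ and $f'(0)>0$. Every entire solution $0\leq u\leq1$ of $\partial_tu=\Delta u+f(u)$ in $\rn$ is a limit in $C^{1,2}_\loc(\real\times\rn)$ of entire solutions with values in $(0,1)$ which satisfy \eqref{e-HN}. In particular, it lies in the closure of the family constructed in \cite{HN01}.
\end{corollary}
\begin{proof}
    The non-zero measures with finite support in $K^\circ=\{|\lambda|<\sqrt r\}$ are dense in the finite measures on $K$. By the main theorem, the corresponding solutions $u^\mu$ are dense in the set of all entire solutions, including $0$ and $1$. Interior parabolic estimates improve $L^1_\loc$-convergence to $C^{1,2}_\loc$-convergence, and $0<u^\mu<1$ by the strong maximum principle. By part a) of the theorem, Lemma~\ref{l-waves}.b) and \eqref{e-comp}, such a $u^\mu$ is bounded by a finite linear combination of exponentials $e_\lambda$ with $|\lambda|<\sqrt r$. For each of them $|\lambda|^2+r>c^*|\lambda|$, so \eqref{e-HN} holds if $c$ is sufficiently close to $c^*$.
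\end{proof}

In the linear theory of \cite{BS} the periods of a solution are dual to a set of zeros of the symbol. In our situation the support of $\mu$ plays this role. The next statement is immediate from part c) of the main theorem.

\begin{corollary}\label{c-periods}
    We have $\tau_zu^\mu\geq u^\mu$ if, and only if, $e_\lambda(z)\geq1$ for all $\lambda\in\supp\mu$. The periods of $u^\mu$ form the linear space $\{z\mid e_\lambda(z)=1\text{ for all }\lambda\in\supp\mu\}$. For $c\in\rn$, the travelling waves $u(t,x)=V(x+ct)\not\equiv 1$, planar or not, correspond one-to-one to the finite measures on $\{\lambda\in K\mid\Lambda(\lambda)+r=\lambda\cdot c\}$.
\end{corollary}

For the Laplace operator we have $e_\lambda(s,y)\geq1$ whenever $|y|\leq c^*s$. Hence, every entire solution satisfies $\partial_tu\geq c^*|\nabla u|$, with equality for the critical planar waves.

The case $c=0$ of Corollary~\ref{c-periods} gives a non-linear counterpart of the strong Liouville theorem in \cite{BS}.

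\begin{corollary}[Liouville]
    The constants $0$ and $1$ are the only solutions of $\Lcal_\psi u+f(u)=0$ with $0\leq u\leq1$ if, and only if, $\{\eta\in\rn\mid\psi(-\iup\eta)=r\}=\emptyset$.
\end{corollary}
\begin{proof}
    By Corollary~\ref{c-periods}, there is a further solution if, and only if, $\Lambda+r$ has a zero in $K$. If $\Lambda(\eta)=-r$ for some $\eta\in\rn$, let $\lambda$ be the first zero of $\Lambda+r$ on the segment from $0$ to $\eta$. Then $\lambda\cdot\nabla\Lambda(\lambda)\leq0$, and so $\lambda\in K$.
\end{proof}

\begin{remark}
\textbf{a)} Assumption (A2) cannot simply be dropped. By \cite{BS}, the space-time generator $\Lcal_\psi-\partial_t$ has the Liouville property if, and only if, $\Re\psi(\xi)>0$ for all $\xi\neq0$. This condition is necessary for our theorem. If $\Re\psi(\xi)=0$ for some $\xi\neq0$, then $\xi\cdot X_t+t\Im\psi(\xi)\in2\pi\mathds{Z}$ almost surely. For any non-constant entire solution $V$ of $V'=f(V)$, the function
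\begin{gather*}
    u(t,x)=V\big(t+\cos(\xi\cdot x-t\Im\psi(\xi))\big)
\end{gather*}
is then an entire solution of \eqref{e-kpp}, and its periods do not form a linear space. We do not know whether the theorem remains true if (A2) is replaced by this necessary condition.

\textbf{b)} Our proof relies on exponential moments. It says nothing about heavy-tailed operators such as the fractional Laplacian.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHLTZ}
A.~Alwan, Z.~Han, J.~Lin, Z.~Tao, A.~Zlato\v s: Multidimensional transition fronts for Fisher--KPP reactions. \emph{Nonlinearity} \textbf{32} (2019) 927--941.

\bibitem{BS}
D.~Berger, R.L.~Schilling: On the Liouville and strong Liouville properties for a class of non-local operators. \emph{Math.\ Scand.} \textbf{128} (2022) 365--388.

\bibitem{bramson}
M.~Bramson: Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem.\ Amer.\ Math.\ Soc.} \textbf{44} (1983), no.~285.

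\bibitem{CC}
J.~Carr, A.~Chmaj: Uniqueness of travelling waves for nonlocal monostable equations. \emph{Proc.\ Amer.\ Math.\ Soc.} \textbf{132} (2004) 2433--2439.

\bibitem{CGS}
X.~Chen, C.~Garban, A.~Shekhar: The fixed points of branching Brownian motion. \emph{Probab.\ Theory Related Fields} \textbf{185} (2023) 839--884.

\bibitem{CD}
G.~Choquet, J.~Deny: Sur l'\'equation de convolution $\mu=\mu*\sigma$. \emph{C.\ R.\ Acad.\ Sci.\ Paris} \textbf{250} (1960) 799--801.

\bibitem{deny}
J.~Deny: Sur l'\'equation de convolution $\mu=\mu*\sigma$. \emph{S\'eminaire Brelot--Choquet--Deny, Th\'eorie du potentiel} \textbf{4} (1959/60), expos\'e no.~5.

\bibitem{HN99}
F.~Hamel, N.~Nadirashvili: Entire solutions of the KPP equation. \emph{Comm.\ Pure Appl.\ Math.} \textbf{52} (1999) 1255--1276.

\bibitem{HN01}
F.~Hamel, N.~Nadirashvili: Travelling fronts and entire solutions of the Fisher--KPP equation in $\real^N$. \emph{Arch.\ Ration.\ Mech.\ Anal.} \textbf{157} (2001) 91--163.

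\bibitem{HNRR}
F.~Hamel, J.~Nolen, J.-M.~Roquejoffre, L.~Ryzhik: A short proof of the logarithmic Bramson correction in Fisher--KPP equations. \emph{Netw.\ Heterog.\ Media} \textbf{8} (2013) 275--289.

\bibitem{LS}
S.P.~Lalley, T.~Sellke: A conditional limit theorem for the frontier of a branching Brownian motion. \emph{Ann.\ Probab.} \textbf{15} (1987) 1052--1061.

\bibitem{LSW}
W.-T.~Li, Y.-J.~Sun, Z.-C.~Wang: Entire solutions in the Fisher--KPP equation with nonlocal dispersal. \emph{Nonlinear Anal.\ Real World Appl.} \textbf{11} (2010) 2302--2313.

\bibitem{sato}
K.~Sato: \emph{L\'evy Processes and Infinitely Divisible Distributions}. Cambridge University Press, Cambridge 1999.

\bibitem{SBM}
R.~Stasi\'nski, J.~Berestycki, B.~Mallein: Derivative martingale of the branching Brownian motion in dimension $d\geq1$. \emph{Ann.\ Inst.\ Henri Poincar\'e Probab.\ Stat.} \textbf{57} (2021) 1786--1810.

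\bibitem{widder}
D.V.~Widder: \emph{The Laplace Transform}. Princeton University Press, Princeton 1941.

\end{thebibliography}

\end{document}
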